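# The top degrees of the tautological Chow ring of the moduli of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Canning, Oprea and Pandharipande proved that the tautological Chow ring of the moduli space of degree 2 K3 surfaces is one-dimensional in codimension 17 and vanishes in codimensions 18 and 19. We prove this in every degree. More generally, we prove the Oprea–Pandharipande conjecture for all polarizing lattices of rank at most 6. We also show that the conjecture fails for a lattice of rank 16.

## 1. Introduction

Let $\Lambda$ be an even lattice of signature $(1,\rho-1)$. Let $\mathcal F_\Lambda$ be the moduli space of $\Lambda$-polarized K3 surfaces, of dimension $n=20-\rho$. For $\Lambda=\langle 2\ell\rangle$ we write $\mathcal F_{2\ell}$. Chow rings have rational coefficients and are identified with those of the arithmetic quotients given by the Torelli theorem.

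We use the definitions of [COP, §2]. The Noether–Lefschetz cycle of a lattice $\Lambda'\supset\Lambda$ is the push-forward of the fundamental class of the whole space $\mathcal F_{\Lambda'}$, with all its components. By Pandharipande–Yin ([PY]; see [COP, Theorem 3]), these cycles generate the tautological ring $\mathsf R^*(\mathcal F_\Lambda)$, defined with canonically normalized kappa classes. This ring contains the Hodge class $\lambda$.

**Conjecture** (Oprea–Pandharipande, 2015; see [COP]). If $n>3$, then $\mathsf R^{n-2}(\mathcal F_\Lambda)\cong\mathbb Q$ and $\mathsf R^{n-1}(\mathcal F_\Lambda)=\mathsf R^{n}(\mathcal F_\Lambda)=0$.

**Previous results.**

- Van der Geer and Katsura [GK] showed that $\lambda^{17}\ne0$ and $\lambda^{18}=0$ on $\mathcal F_{2\ell}$.
- Petersen [Pe] proved the vanishing for $\mathcal F_{2\ell}$ in cohomology.
- Canning and Kong [CK] proved the conjecture for the hyperbolic plane $\Lambda=U$.
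- Canning, Oprea and Pandharipande [COP, Theorem 1(ii)] proved it for $\mathcal F_2$.

The last two papers compute the whole Chow ring. To my knowledge they give the only known cases. For $\ell>1$, one-dimensionality was open even in cohomology, where it is raised as a question in [Pe] and [PY].

**New results.**

**Theorem 1.** *If $\Lambda$ has rank at most $6$, then*
$$\mathsf R^{n-2}(\mathcal F_\Lambda)=\mathbb Q\lambda^{n-2}\neq0,\qquad \mathsf R^{n-1}(\mathcal F_\Lambda)=\mathsf R^{n}(\mathcal F_\Lambda)=0 .$$
*In particular, $\mathsf R^{17}(\mathcal F_{2\ell})\cong\mathbb Q$ and $\mathsf R^{18}(\mathcal F_{2\ell})=\mathsf R^{19}(\mathcal F_{2\ell})=0$ for every $\ell\ge1$.*

This follows from a theorem on orthogonal Shimura varieties. Its terms are defined in §2.

**Theorem 2.** *Let $X=\Gamma\backslash D$ be a connected orthogonal Shimura variety of dimension $n\ge14$, attached to a quadratic space $V$ over $\mathbb Q$. Let $j\in\{0,1,2\}$.*

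*(a) We have $\lambda^{n-1}=0$. For every irreducible special subvariety $Z$ of dimension $d>j$, the Chow class $\lambda^{d-j}[Z]$ is a multiple of $\lambda^{n-j}$.*

*(b) Let $L\subset V$ be a $\Gamma$-stable even lattice with $\Gamma$ acting trivially on $L^\vee/L$. Suppose $L^\vee/L$ is generated by $n-8$ elements if $n$ is even, and by $n-10$ elements if $n$ is odd. Then every Heegner cycle $Z(T,\mu)$ of dimension $j$ is a multiple of $\lambda^{n-j}$.*

The next statement answers Petersen's question.

**Corollary 3.** *For every $\ell\geq 1$, $W_{34}H^{34}(\mathcal F_{2\ell},\mathbb Q)=\mathbb Q\lambda^{17}$.*

Some restriction on the rank is necessary.

**Proposition 4.** *There is a lattice $\Lambda$ with $n=4$ and $\mathsf R^3(\mathcal F_\Lambda)\ne0$.*

**Scope.** Theorem 1 extends part (ii) of the main theorem of [COP] to all degrees. We do not compute the full Chow ring, and ranks 7 to 15 remain open. We also make no claim in Chow about a single component of a reducible Noether–Lefschetz cycle of dimension at most 2. Theorem 2(a) and Corollary 3 do apply to single components.

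**Method.** A linear form on a Chow group gives a Siegel modular form of weight $(n+2)/2$. At the finite places this form behaves like a theta series of signature $(n,2)$. At infinity it behaves like one of signature $(n+2,0)$. These local data are incoherent in Kudla's sense. In large genus we show that a nonzero form would nevertheless produce a global theta lift, which is impossible (§§5–6). A separate argument treats special divisors (§4).

The link between liftings of modular forms, poles and theta series goes back to Weissauer [W2]. The theta series of §4 appear in work of Bruinier–Freitag [BF] on local Picard groups at the boundary; see also [LY].

## 2. Special cycles

In §§2–6 Chow groups have complex coefficients. This does not affect linear relations among rational classes. Put $\mathbf e(x)=e^{2\pi ix}$.

Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, and put $m=n+2$. Let $D$ be a component of its period domain, and let $\Gamma\subset\mathrm{Spin}(V)(\mathbb Q)$ be a neat congruence subgroup. Then $X=\Gamma\backslash D$ is smooth and quasi-projective. Every congruence quotient has a finite cover of this form. Pull-back to a finite cover is injective, so it suffices to treat such $X$. The class $\lambda$ is the first Chern class of the tautological line bundle.

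A positive definite subspace $A\subset V$ gives a variety $X_A$ of the same kind, attached to $A^\perp$ and $\Gamma\cap\mathrm{Spin}(A^\perp)$. There is a finite map $i_A:X_A\to X$, whose image is an irreducible *special subvariety*. Put $Z(A)=i_{A*}[X_A]$.

For $x\in V^r$ with span $A$, put $Z(x)=(-\lambda)^{r-\dim A}Z(A)$ if $A$ is positive definite or zero. Put $Z(x)=0$ otherwise. Let
$$S^r=S^r(X)\subset \mathrm{CH}^r(X)$$
be the span of the $Z(x)$.

Write $V_f=V\otimes\mathbb A_f$ and $Q(x)=\frac12((x_i,x_j))$. For a Schwartz function $\varphi\in\mathcal S(V_f^r)$, let $\varphi^\Gamma$ be its average over the closure $\bar\Gamma\subset \mathrm{Spin}(V_f)$. Define
$$Z(T,\varphi)=\sum_{x\in\Gamma\backslash V^r,\ Q(x)=T}\varphi^\Gamma(x)Z(x).$$
The *Heegner cycle* $Z(T,\mu)$, for $\mu\in(L^\vee/L)^r$, is the case $\varphi=1_{\mu+\hat L^r}$.

**Lemma 2.1.** *For $r\le n-1$, the classes $Z(T,\varphi)$ span $S^r$.*

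*Proof.* From the definition,
$$Z(\mathrm{diag}(T,0),\varphi)=-\lambda\, Z(T,\varphi(\cdot,0)).\tag{1}$$
So it suffices to obtain $Z(x)$ when $T=Q(x)$ is positive definite.

Let $x'\in V^r\cap\bar\Gamma x$. The elements of $\mathrm{Spin}(V)$ carrying $x$ to $x'$ form a torsor under $\mathrm{Spin}(x^\perp)$. The space $x^\perp$ is indefinite of dimension at least 3, so this torsor has a real point. By the Hasse principle and strong approximation it has a rational point in $\bar\Gamma$. Hence $x'\in\Gamma x$.

A lattice contains finitely many $\Gamma$-orbits of tuples with a given $T$. Therefore $Z(x)=Z(T,\varphi)$, where $\varphi$ is the characteristic function of a small $\bar\Gamma$-stable neighbourhood of $\bar\Gamma x$. ∎

Our geometric input is Kudla's modularity conjecture. It was proved by Bruinier and Raum [BR], building on work of Borcherds and W. Zhang.

**Modularity theorem.** *Let $r\le n$, and let $\alpha$ be a linear form on $\mathrm{CH}^r(X)$. Then*
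$$F_\varphi=\sum_{T\ge0}\alpha(Z(T,\varphi))\,q^T$$
*is a holomorphic Siegel modular form of genus $r$ and weight $m/2$. The map $\varphi\mapsto F_\varphi$ is equivariant for the Weil representation $\omega$ of $\mathrm{Mp}_{2r}(\mathbb A_f)$.*

The statement in [BR] gives equivariance under $\mathrm{Mp}_{2r}(\mathbb Z)$ for every even lattice. Equivariance under the rational Siegel parabolic follows from the definition. Together they give the adelic form above; compare [YZZ].

We call $F$ *the series of $\alpha$*. By (1), the Siegel operator sends $F_\varphi$ to $f_{\varphi(\cdot,0)}$, where $f$ is the series of $\alpha(-\lambda\,\cdot)$. If $\alpha$ kills $\lambda S^{r-1}$, then all singular coefficients of all $F_\varphi$ vanish, so every $F_\varphi$ is a cusp form.

## 3. Automorphic tools

### 3.1. A Maass–Selberg identity

Let $G$ be $\mathrm{Sp}_{2k+2}$ or its metaplectic cover. Let $P$ be the parabolic with Levi factor $M_P=\mathrm{GL}_1\times\mathrm{Sp}_{2k}$, and let $K$ be the standard maximal compact subgroup. Let $a(g)>0$ be the absolute value of the $\mathrm{GL}_1$-coordinate in the Iwasawa decomposition.

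Let $\pi$ be an irreducible cuspidal representation of $\mathrm{Sp}_{2k}$, and let $\eta$ be a Hecke character with $\eta^2=1$. In the metaplectic case $\pi$ is genuine, and $\eta$ is multiplied by the standard genuine character. Let $I$ be the space of $K$-finite vectors in $\mathrm{Ind}_P^G(\eta\otimes\pi)$.

For $u\in I$, let $E(u,s)$ be the Eisenstein series attached to $\eta|\cdot|^s\otimes\pi$. Let $M(s):I\to I$ be the intertwining operator. Both converge absolutely for $\operatorname{Re}s>k+1$, and $E(u,s)$ has the same poles as $M(s)u$ [MW].

**Lemma 3.1.** *Let $\Psi$ be a smooth function of moderate growth on $G(\mathbb Q)\backslash G(\mathbb A)$, with constant term $\Psi_P$. Suppose there are $s_1\in\mathbb R$ and a linear form $\beta$ on $I$ such that, for all $u\in I$ and $a>0$,*
$$\int_K\int_{M_P(\mathbb Q)\backslash M_P(\mathbb A)^1}u(hg)\,\overline{\Psi_P(ahg)}\,dh\,dg=a^{k+1+s_1}\beta(u).$$

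*(a) If $s_1<0$ and $\beta\neq0$, then some $E(u,s)$ has a pole at $s=-s_1$.*

*(b) If $s_1>0$ and $M(s)u$ is holomorphic at $s_1$, then $\beta(M(s_1)u)=0$.*

*Proof.* Truncate $E(u,s)$ at a large height $C$. The truncation $\wedge^CE(u,s)$ is rapidly decreasing, and it is holomorphic in $s$ wherever $E(u,s)$ is [MW]. For large $\operatorname{Re}s$ it is the sum over $P(\mathbb Q)\backslash G(\mathbb Q)$ of
$$1_{a\le C}\,a^{k+1+s}u-1_{a>C}\,a^{k+1-s}M(s)u .$$
Since $u$ is cuspidal on the Levi factor and $\Psi$ has moderate growth, we may unfold for large $\operatorname{Re}s$. This gives
$$\langle\wedge^CE(u,s),\Psi\rangle=\beta(u)\frac{C^{s+s_1}}{s+s_1}-\beta(M(s)u)\frac{C^{s_1-s}}{s-s_1}.$$
Continue meromorphically, and take residues at $-s_1$ and at $s_1$ respectively. ∎

### 3.2. Theta lifts

Here all quadratic spaces have even dimension, and $\chi_{V'}$ is the discriminant character of $V'$. Let $\pi$ be an irreducible cuspidal representation of $\mathrm{Sp}_{2k}(\mathbb A)$.

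Say that $\pi$ *lifts to* $V'$ if its global theta lift to $\mathrm O(V')$ is nonzero. In that case, after replacing $V'$ by $-V'$ if necessary, every $\pi_v$ is a quotient of the Weil representation $\mathcal S((V'_v)^k)$. We use three known theorems.

**(T1)** (Kudla–Rallis [KR, Theorem 7.2.5].) Let $\chi$ be a unitary Hecke character. Suppose the partial standard $L$-function $L^S(s,\pi\otimes\chi)$ has a pole at a real point $s_0>1$. Then $s_0$ is an integer, and $\pi$ lifts to a space of dimension $2k+2-2s_0$.

**(T2)** (Mœglin [Mo]; see also Jiang–Wu [JW].) Let $s_0>0$ be the largest pole of the Eisenstein series attached to $\eta|\cdot|^s\otimes\pi$. Then $\pi$ lifts to a space $V'$ with $\chi_{V'}=\eta$ and $\dim V'\le2k+2-2s_0$.

**(T3)** (Conservation inequality; Sun–Zhu [SZ].) Let $v$ be any place of $\mathbb Q$. Suppose an irreducible representation of $\mathrm{Sp}_{2k}(\mathbb Q_v)$ is a quotient of the Weil representations of two spaces with the same discriminant character. If their dimensions add up to less than $4k+4$, the two spaces are Witt equivalent.

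Assume $m$ is even. Call $\pi$ *of type $V$* if $\pi_p$ is a quotient of $\mathcal S(V_p^k)$ for every prime $p$, and $\pi_\infty$ is the unitary lowest weight module of scalar weight $m/2$. This module is a quotient of the Weil representation of signature $(m,0)$: it is the summand generated by the Gaussian.

If the series of a linear form consists of cusp forms, then every irreducible summand of the representation it generates is of type $V$.

**Lemma 3.2.** *Let $\pi$ be of type $V$, with $k\ge m/2$. Then $\pi$ does not lift to any $V'$ with $\dim V'\le m$ and $\chi_{V'}=\chi_V$.*

*Proof.* Suppose it does. Since $2m<4k+4$, (T3) shows that $V'_p$ is Witt equivalent to $V_p$ for all $p$. It also shows that $V'_{\mathbb R}$ has signature difference $m$. Then $V'\oplus(-V)$ is split at every prime and has signature difference $m-(m-4)=4$. Weil's reciprocity law forces this number to be divisible by 8, a contradiction. ∎

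## 4. Special divisors

Let $W$ be a positive definite rational quadratic space of dimension $N\ge2$. Let $\Theta_W$ be the span of the cusp forms
$$\sum_{y\in W}\varphi'(y)\,h(y)\,\mathbf e(Q(y)\tau),$$
where $\varphi'\in\mathcal S(W_f)$ and $h$ is a harmonic homogeneous quadratic polynomial. They have weight $N/2+2$. Let $H$ be the hyperbolic plane. In this section $m$ may have either parity.

**Proposition 4.1.** *Suppose $n\ge4$ and $V\cong W\oplus H^2$. Let $\alpha$ be a linear form on $\mathrm{CH}^{n-2}(X)$, and let $f$ be the genus one series of $\alpha(\lambda^{n-3}\,\cdot)$. Then every $f_\varphi$ is Petersson-orthogonal to $\Theta_W$.*

We argue by induction on $n$. Let $F$ be the genus two series of $-\alpha(\lambda^{n-4}\,\cdot)$, in the variable $\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$. The constant term of $F_\varphi$ in $\tau'$ is $f_{\varphi(\cdot,0)}(\tau)$.

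### 4.1. The case $n=4$

Choose an isometry $\zeta:W_{\mathbb R}\to\mathbb C$, so that $Q=|\zeta|^2$. The harmonic quadratics are spanned by $\zeta^2$ and $\bar\zeta^2$. By symmetry it suffices to treat $\zeta^2$. Let $\theta_{\varphi'}$ be the corresponding theta series.

Put $V^\sharp=V\oplus(-W)$, a split space of dimension 8. Using the Petersson product normalized to be independent of the level, define
$$B(\varphi\otimes\bar\varphi')=\langle f_\varphi,\theta_{\varphi'}\rangle .$$
This is an $\mathrm{SL}_2(\hat{\mathbb Z})$-invariant linear form on $\mathcal S(V^\sharp_f)$. We must show $B=0$.

*Step 1: $B(1_{\hat M})=0$ for every even unimodular lattice $M\subset V^\sharp$.*

The form $F_\varphi$ has weight 3, so it gives a holomorphic 3-form $\Omega_\varphi=F_\varphi\,d\tau\wedge dz\wedge d\tau'$. For $\varphi'\in\mathcal S(W_f^2)$ put
$$\xi_{\varphi'}=\sum_{y,x\in W}\varphi'(y,x)\,\mathbf e\big(Q(y)\tau+(y,x)z+Q(x)\tau'\big)\,\sigma_1\wedge\sigma_2,$$
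where
$$\sigma_1=\zeta(y)d\tau+\zeta(x)dz,\qquad \sigma_2=\zeta(y)dz+\zeta(x)d\tau'.$$
This is a theta series with pluriharmonic coefficients, of weight $\mathrm{Sym}^2\otimes\det$. So $\varphi'\mapsto\xi_{\varphi'}$ is an equivariant map to holomorphic 2-forms; compare [W1]. Each term is closed, because the differential of the argument of $\mathbf e$ is $\overline{\zeta(y)}\sigma_1+\overline{\zeta(x)}\sigma_2$.

Write $1_{\hat M^2}=\sum_i\varphi_i\otimes\bar\varphi_i'$. Then $\sum_i\Omega_{\varphi_i}\otimes\bar\xi_{\varphi_i'}$ is $\mathrm{Sp}_4(\mathbb Z)$-invariant.

All these forms descend to a Siegel threefold of sufficiently divisible principal level. Its Igusa compactification is smooth with normal crossing boundary. The boundary components $\Delta$ are elliptic modular surfaces, and $\mathrm{Sp}_4(\mathbb Z)$ permutes them transitively.

Consider the component $\tau'=i\infty$. There $\Omega_\varphi$ has at most a logarithmic pole, with residue a constant times $f_{\varphi(\cdot,0)}\,d\tau\wedge dz$. The form $\xi_{\varphi'}$ extends holomorphically, since every term containing $d\tau'$ has $Q(x)>0$. Its restriction is $\theta_{\varphi'(\cdot,0)}\,d\tau\wedge dz$. By equivariance the same extension properties hold along all components.

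The residue theorem now gives
$$\sum_\Delta\int_\Delta\sum_i\operatorname{Res}_\Delta\Omega_{\varphi_i}\wedge\bar\xi_{\varphi_i'}=0 .$$
By invariance all components contribute equally. Integrating along the elliptic fibres shows that the contribution of $\tau'=i\infty$ is a nonzero multiple of $B(1_{\hat M})$. This proves Step 1.

*Step 2: the functions $1_{\hat M}$ span the $\mathrm{SL}_2(\hat{\mathbb Z})$-invariants in $\mathcal S(V_f^\sharp)$.*

This is a form of a theorem of Nebe–Rains–Sloane [NRS]. Here is a proof. Write $V^\sharp=J\oplus J^*$ with $J$ and $J^*$ isotropic. A partial Fourier transform identifies $\mathcal S(V_f^\sharp)$ with $\mathcal S(J_f^2)$, where $\mathrm{SL}_2$ acts linearly on pairs $(u,v)$.

Let $A\subset J$ be a lattice and $b$ a rational alternating form on $J$. The lattice
$$\{(u,u^*):u\in A,\ u^*-b(u,\cdot)\in A^*\}$$
is even unimodular. Its characteristic function becomes a nonzero multiple of
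$$1_{\hat A}(u)\,1_{\hat A}(v)\,\psi(b(u,v)),$$
where $\psi$ is the additive character used in the Fourier transform.

These functions are closed under products. They separate $\mathrm{SL}_2(\hat{\mathbb Z})$-orbits, because an orbit is determined by $\hat{\mathbb Z}u+\hat{\mathbb Z}v$ and $u\wedge v$. On a compact space, a unital algebra of locally constant functions that separates points contains all locally constant functions. Apply this to $\hat A_0^2/\mathrm{SL}_2(\hat{\mathbb Z})$ for each lattice $A_0$. This proves Step 2.

Thus $B$ kills all invariant vectors. Since $B$ is invariant, averaging gives $B=0$.

### 4.2. The inductive step

Let $n\ge5$. Fix $0\ne x_0\in W$. Put $t=Q(x_0)$, $W'=x_0^\perp\subset W$ and $\kappa=(m-1)/2$.

*Step 1: Fourier–Jacobi coefficients.* Let $b\in\mathbb Q^\times$. The coefficient of $\mathbf e(tb^2\tau')$ in $F_\varphi$ is a finite sum over $\Gamma$-orbits of vectors $x$ with $Q(x)=tb^2$. Write $y=cx+y'$ with $y'\perp x$. Then $Z(y,x)=i_{x*}Z(y')$. So this coefficient is a finite sum of products
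$$\Big(\sum_{c\in\mathbb Q}\varphi_1(c)\,\mathbf e\big(tb^2(c^2\tau+2cz)\big)\Big)\cdot g(\tau).\tag{2}$$
Here $g$ belongs to the genus one series on $X_x$ of the form $\alpha(i_{x*}(\lambda^{n-4}\,\cdot))$. By Witt's theorem $x^\perp\cong W'\oplus H^2$. By induction, $g\perp\Theta_{W'}$.

*Step 2: a constant term.* Let $\vartheta$ be a genus two theta series of weight $1/2$ for the line $\mathbb Qx_0$, with arbitrary finite Schwartz function. Its Fourier–Jacobi indices are the numbers $tb^2$. For $b\ne0$ its coefficients have the form of the first factor in (2). Its coefficient $\vartheta_0$ of index zero is an arbitrary genus one theta series of weight $1/2$ for $\mathbb Qx_0$.

Regard $\Psi=F_\varphi\bar\vartheta$ as an adelic function on $\mathrm{Sp}_4$ or $\mathrm{Mp}_4$. It has moderate growth and $K_\infty$-type $\det^\kappa$. We compute $\Psi_P$ at the point of the Levi factor with coordinates $\tau$ and $\tau'=ia^2$. Translation by finite adeles only changes the Schwartz functions, so this determines $\Psi_P$.

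Integration over $\operatorname{Re}\tau'$ pairs Fourier–Jacobi coefficients of equal index.

- For $b\ne0$, integration over $z$ and orthogonality of theta functions leave a linear combination of the adelic lifts of the forms $g$ in (2). Its coefficients do not depend on $\tau$.
- The index zero contributes $a^{(m+1)/2}$ times the product of the adelic lifts of $f_{\varphi(\cdot,0)}$ and $\bar\vartheta_0$. On this term $\mathrm{GL}_1(\mathbb A)$ acts by $\eta|\cdot|^{(m+1)/2}$, with $\eta$ as in §3.1.

Let $\pi$ be an irreducible summand of the cuspidal representation generated by $\Theta_{W'}$. By Step 1, the terms with $b\ne0$ are orthogonal to $\pi$. So the hypothesis of Lemma 3.1 holds with $k=1$ and
$$s_1=\tfrac{m+1}2-2=\kappa-1\ge2 .$$

*Step 3: on the $\det^\kappa$-isotypic part of $I$, the operator $M(s)$ is holomorphic and bijective at $s_1$.*

At infinity, $\pi_\infty$ is the discrete series of weight $\kappa$. It embeds in a principal series with exponent $\kappa-1$. Factor $M_\infty(s)$ into three rank one operators. On the type $\det^\kappa$ they act, up to nowhere vanishing entire factors, by
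$$\frac{\Gamma(\frac{s-\kappa+1}2)}{\Gamma(\frac{s-\kappa+2}2)},\qquad
\frac{\Gamma(s)}{\Gamma(\frac{s+1+\kappa}2)\Gamma(\frac{s+1-\kappa}2)},\qquad
\frac{\Gamma(\frac{s+\kappa-1}2)}{\Gamma(\frac{s+\kappa}2)}.$$
These are the usual $\mathrm{SL}_2$ formulas in weights $0$, $\kappa$ and $0$. The factor $\Gamma(\frac{s-\kappa+1}2)$ cancels, so the product is finite and nonzero at $s=\kappa-1$.

Now let $p$ be a prime. If $\pi_p$ is supercuspidal, then $M_p(s)$ is holomorphic and nonzero for $s>0$. The induced representation is irreducible for real $s>3/2$, by [ST] for $\mathrm{Sp}_4$ and [HM] for $\mathrm{Mp}_4$. Hence $M_p(s_1)$ is bijective.

Otherwise $\pi_p$ embeds in a principal series of real exponent $x$, and $|x|\le1$ by unitarity. If $s_1=2$, then $W'$ is binary, so $\pi$ is dihedral and $x=0$. In all cases $s_1-|x|>1$. The three rank one operators have exponents $s_1-x$, $s_1$ and $s_1+x$, all greater than 1. They are therefore convergent and bijective. So $M_p(s_1)$ is injective, and it is bijective by admissibility.

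It remains to check that the product of the unramified factors converges absolutely. For $s_1>2$ we are in the range of absolute convergence of $M(s)$. For $s_1=2$ these factors are $L_p(s,\pi\otimes\eta)/L_p(s+1,\pi\otimes\eta)$ with $\pi_p$ tempered, and the product again converges.

*Step 4: conclusion.* Lemma 3.1(b) and Step 3 give $\beta=0$. This holds for every $\pi$, so every $f_\varphi$ is orthogonal to $\vartheta_0\cdot\Theta_{W'}$. Thus $f_\varphi$ is orthogonal to all theta series of $W$ whose harmonic polynomial factors through the projection to $W'$.

As $x_0$ varies, these polynomials span a nonzero $\mathrm O(W)(\mathbb Q)$-stable subspace of the harmonic quadratics. By Zariski density and irreducibility this is the whole space. Proposition 4.1 follows. ∎

### 4.3. Theta series span the cusp forms

The following is a case of the basis problem. We include a proof because we need all levels.

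**Lemma 4.2.** *Let $N=\dim W\ge6$. A cusp form $g$ of weight $N/2+2$ on a congruence subgroup that is orthogonal to $\Theta_W$ is zero.*

*Proof.* Fix a rational number $t>0$. We show that the Fourier coefficient $c(g;t)$ vanishes.

Write $W=\langle t\rangle\oplus W'$, with $Q(b,y')=tb^2+Q(y')$. The polynomial $(N-1)tb^2-Q(y')$ is harmonic. So $\Theta_W$ contains the Rankin–Cohen brackets
$$[\theta_1,\theta_2]=(N-1)(\partial\theta_1)\theta_2-\theta_1\,\partial\theta_2,\qquad \partial=\tfrac1{2\pi i}\tfrac d{d\tau},$$
where $\theta_1$ and $\theta_2$ are theta series of $\langle t\rangle$ and $W'$ with Schwartz functions $\varphi_1$ and $\varphi_2$.

By the Siegel–Weil formula [We], averaging over the genus replaces $\theta_2$ by an absolutely convergent Eisenstein series $E$. Its finite section is $\Phi(k)=(\omega(k)\varphi_2)(0)$. This section lies in a principal series of exponent $(N-3)/2>1$, which is irreducible at every prime. Hence every finite section $\Phi$ occurs.

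Unfolding $\langle[\theta_1,E],g\rangle=0$ gives
$$\int_{\mathrm{SL}_2(\hat{\mathbb Z})}\Phi(k)\sum_{b\in\mathbb Q^\times}(\omega(k)\varphi_1)(b)\,\overline{c(kg;tb^2)}\,|b|^{-N}\,dk=0 .$$
The unfolding converges absolutely. Indeed, with $y=\operatorname{Im}\tau$, we have $g=O(y^{-N/4-1})$, and the horizontal mean of $|\partial\theta_1|$ is $O(y^{-5/4})$ by Parseval.

Take $\varphi_1=1_{1+R\hat{\mathbb Z}}$ with $R$ sufficiently divisible. Then take $\Phi$ supported sufficiently close to the upper triangular subgroup. The terms $b$ and $-b$ agree, and the identity becomes
$$c(g;t)+\sum_{b>1,\ (b,R)=1}\varepsilon_b\,c(g_b;tb^2)\,b^{-N}=0 .$$
Here $b$ runs over integers, $|\varepsilon_b|=1$, and $g_b$ is one of the finitely many translates of $g$ by $\mathrm{Mp}_2(\mathbb Z)$.

The terms of the sum are $O(b^{-3/2})$, uniformly in $R$. This follows from Hecke's bound for $N\ge7$ and from Deligne's bound for $N=6$. Letting $R$ run through factorials gives $c(g;t)=0$. ∎

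**Corollary 4.3.** *If $n\ge8$, then $\lambda^{n-3}S^1=\mathbb C\lambda^{n-2}$ and $\lambda^{n-1}=0$.*

*Proof.* By Meyer's theorem $V\cong W\oplus H^2$, with $\dim W\ge6$. Let $\alpha$ kill $\lambda^{n-2}$. Then the forms $f_\varphi$ of Proposition 4.1 are cuspidal, so they vanish by that proposition and Lemma 4.2. By Lemma 2.1, $\alpha$ kills $\lambda^{n-3}S^1$. This proves the first claim.

For the second, take a positive vector $x$ in an even lattice $L$. Shrink $\Gamma$ so that $\gamma x-x\in RL$ for all $\gamma\in\Gamma$, where $R^2>4Q(x)$. If $x$ and $\gamma x$ are orthogonal to a common negative plane, then they lie in a positive definite space and $Q(\gamma x-x)\le4Q(x)$. This forces $\gamma x=x$. So $X_x\to X$ is an embedding. Its normal bundle has class $-\lambda$, and hence $Z=Z(x)$ satisfies $Z^2=-\lambda Z$.

Write $\lambda^{n-3}Z=c\lambda^{n-2}$. The class $\lambda$ is ample on the Baily–Borel compactification, whose boundary has dimension at most one. Two general hyperplane sections therefore meet in a complete subvariety of $X$. Both $\lambda^{n-3}Z$ and $\lambda^{n-2}$ have positive degree on it, so $c>0$. Finally
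$$c^2\lambda^{n-1}=\lambda^{n-3}Z^2=-c\lambda^{n-1},$$
which gives $\lambda^{n-1}=0$. ∎

## 5. Proof of Theorem 2(a)

**Proposition 5.1.** *If $m$ is even and $m/2\le k\le n-1$, then $\lambda S^k=\lambda^2S^{k-1}$.*

*Proof.* Let $\alpha$ be a linear form on $\mathrm{CH}^{k+1}(X)$ that kills $\lambda^2S^{k-1}$. Let $F$ be its series, and let $f$ be the series of $\alpha(-\lambda\,\cdot)$. Every $f_\varphi$ is a cusp form of genus $k$. By Lemma 2.1 it suffices to show $f=0$.

Suppose not. Let $\pi$ be an irreducible summand of the representation generated by the $f_\varphi$. It is of type $V$. The constant term of $F_\varphi$ along $P$, restricted to $\mathrm{GL}_1\times\mathrm{Sp}_{2k}$, is
$$\chi_V|\cdot|^{m/2}\otimes f_{\varphi(\cdot,0)}.$$
For suitable $\varphi$, Lemma 3.1(a) therefore applies to $\Psi=F_\varphi$, with $\eta=\chi_V$ and $s_1=m/2-k-1<0$.

So the Eisenstein series has a pole at $k+1-m/2$. By (T2), $\pi$ lifts to a space $V'$ with $\chi_{V'}=\chi_V$ and $\dim V'\le m$. This contradicts Lemma 3.2. ∎

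*Proof of Theorem 2(a).* The vanishing of $\lambda^{n-1}$ is in Corollary 4.3. We prove $\lambda^{d-j}Z(A)\in\mathbb C\lambda^{n-j}$ by descending induction on $d=\dim X_A$. The case $d=n$ is trivial.

Suppose $7\le d<n$. Choose a hyperplane $A'\subset A$. Apply Corollary 4.3 to $X_{A'}$, which has dimension $d+1\ge8$, and push forward. We get $\lambda^{d-2}Z(A)\in\mathbb C\lambda^{d-1}Z(A')$. Multiply by $\lambda^{2-j}$ and use induction.

Suppose $j<d\le6$. Choose $A'\subset A$ with $\dim X_{A'}=14$. Apply Proposition 5.1 to $X_{A'}$, with $m=16$ and $k=14-d\in[8,13]$. It expresses $\lambda^{d-j}Z(A)$ as a combination of classes $\lambda^{d'-j}Z(A'')$ with $d'=\dim X_{A''}>d$. Induction applies again. ∎

Equivalently, we have shown
$$\lambda S^{r-1}=\mathbb C\lambda^r\qquad(n\ge14,\ \ n-2\le r\le n).\tag{3}$$

## 6. Proof of Theorem 2(b)

Here there is no form of higher genus to supply a pole. We obtain one from the Satake parameters instead.

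**Lemma 6.1.** *Let $m\ge16$ be even and $r\ge m-4$. Every cuspidal representation $\pi$ of $\mathrm{Sp}_{2r}$ of type $V$ lifts to a space of even dimension at most $m$.*

*Proof.* Put $\nu=r-m/2$. Then $\nu\ge m/4\ge4$. For an unramified prime $p$, let $c_p$ be the multiset of the $2r+1$ Satake eigenvalues of $\pi_p$, multiplied by $\chi_V(p)$. Call $\log_p|z|$ the *exponent* of $z$. The following hold outside a finite set $S$ of places.

(i) The multiset $c_p$ is stable under inversion and contains $p^\nu$. The second fact is the unramified theta correspondence [Ra].

(ii) The multiset $c_p$ is a disjoint union of *strings* $\{z,zp^{-1},\dots,zp^{-l}\}$, each with mean exponent in $(-1,1)$. This follows from the classification of the unramified unitary dual [BM], [MT].

(iii) There are unitary cuspidal representations $\tau_i$ of general linear groups and real numbers $a_i$, independent of $p$, such that $c_p$ is the disjoint union of the *blocks* $p^{a_i}c(\tau_{i,p})$. Here $c(\tau_{i,p})$ is the multiset of Satake eigenvalues. This is the functorial lift to $\mathrm{GL}_{2r+1}$ of Cai–Friedberg–Kaplan [CFK, Theorem 1]. Each $c(\tau_{i,p})$ is stable under $z\mapsto1/\bar z$ and has exponents in $(-\frac12,\frac12)$ [JS].

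*Counting strings.* Give an element of $c_p$ mass 2, 1 or 0 according as its exponent is positive, zero or negative. By (i), the total mass is
$$2r+1=2\nu+1+m\le6\nu+1 .$$
Call a string *long* if it contains an exponent greater than $\nu-1$. By (ii), a long string descends to negative exponents. So its mass is at least $2\nu$. The mass is at least $2\nu+1$ if the string contains an exponent $\ge\nu$, and at least $2\nu+2$ if it contains an exponent $>\nu$.

Hence there are at most three long strings. If there are three, then $p^\nu$ is the only element of exponent $\ge\nu$, and exactly three elements have exponent $>\nu-1$.

*The top block is a character.* Let $a=a_1$ be the largest $a_i$, and let $\tau=\tau_1$ be a representation of $\mathrm{GL}_h$. Since $p^\nu\in c_p$, we have $a>\nu-\frac12$. The elements of the first block have exponents greater than $\nu-1$, and any two of these exponents differ by less than 1. So these elements lie in $h$ distinct long strings, and $h\le3$.

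Suppose $h\ge2$, and let $p\notin S$.

- If there are two long strings, then $h=2$ and the first block meets the string of $p^\nu$. So $\tau_p$ has a positive real eigenvalue.
- If there are three, the mean exponent $a$ of the first block is less than $\nu$. The block containing $p^\nu$ then has $\nu-\frac12<a_i<\nu$. So it has at least two elements, all of exponent $>\nu-1$. There are only three such elements, so this block is the first block. Hence $\tau_p$ has the eigenvalue $p^{\nu-a}>1$.

If $h=3$, the second case holds for all $p\notin S$. The eigenvalues of $\tau_p$ are then $p^{\pm(\nu-a)}$ and a number of modulus one. This contradicts the absolute convergence of the Euler product of $\tau$ for $\operatorname{Re}s>1$ [JS].

If $h=2$, let $\omega_\tau$ be the central character. For each $p\notin S$ the eigenvalues are either $\{1,\omega_\tau(p)\}$, or $\{p^x,p^{-x}\}$ with $x$ real and $\omega_\tau(p)=1$. Comparing Euler factors gives
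$$|L^S(s,\tau)|\ge\zeta^S(s)\,|L^S(s,\omega_\tau)|\qquad(s>1).$$
The right side tends to infinity as $s\to1$, while $L^S(s,\tau)$ is entire. This is again a contradiction.

*The pole.* So $\tau$ is a character, and
$$L^S(s,\pi\otimes\chi_V\tau^{-1})=\prod_iL^S(s-a_i,\tau_i\otimes\tau^{-1}).$$
At $s_0=1+a$ the first factor has a pole, and no factor vanishes [JS]. By (T1), $a$ is an integer, so $a\ge\nu$. Again by (T1), $\pi$ lifts to a space of dimension $2r-2a\le m$. ∎

The discriminant of this space might differ from that of $V$. The hypothesis on the lattice rules this out.

**Proposition 6.2.** *In the situation of Theorem 2(b), suppose $m$ is even. Then $Z(T,\mu)\in\lambda S^{r-1}$ for $n-2\le r\le n$.*

*Proof.* Suppose not. Then some $\alpha$ kills $\lambda S^{r-1}$ but not $Z(T,\mu)$. Its series is cuspidal. Projecting to an irreducible summand gives a representation $\pi$ of type $V$ and an equivariant map $\mathcal S(V_f^r)\to\pi_f$ that is nonzero on $1_{\mu+\hat L^r}$. By Lemma 6.1, $\pi$ lifts to some $V'$ with $\dim V'\le m$.

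We claim that $\chi_{V'}\chi_V$ is unramified at every prime $p$.

By hypothesis $L_p=L_1\oplus L_2$, where $L_1$ is even unimodular of even rank and $L_2$ has rank at most $m-10$. Put $V_2=L_2\otimes\mathbb Q_p$ and $K_p=\mathrm{Sp}_{2r}(\mathbb Z_p)$. The vector $1_{L_1^r}$ is $K_p$-fixed. So $\pi_p$ shares a $K_p$-type with $\mathcal S(V_2^r)$. It is also a quotient of $\mathcal S((V_p')^r)$. Therefore the Weil representation of
$$Y=V'_p\oplus(-V_2)$$
has a nonzero $K_p$-fixed vector $\phi\in\mathcal S(Y^r)$.

Iwahori-fixed vectors in a smooth representation inject into its Jacquet modules. For the Siegel parabolic, the Jacquet map of $\mathcal S(Y^r)$ is restriction to the cone $Q(x)=0$. Hence $\phi(x)\ne0$ for some $x\in Y^r$ with totally isotropic span.

This span has dimension at most $\frac12\dim Y\le m-5<r$. After acting by $\mathrm{GL}_r(\mathbb Z_p)$ we may assume $x_r=0$. For $u\in\mathbb Z_p^\times$, invariance under $\mathrm{diag}(1,\dots,1,u)\in\mathrm{GL}_r(\mathbb Z_p)$ gives $\phi(x)=\chi_Y(u)\phi(x)$. So $\chi_Y$ is unramified. The discriminant character of $L_1$ is also unramified, and the claim follows.

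A quadratic character of $\mathbb Q$ that is unramified at every prime is trivial. So $\chi_{V'}=\chi_V$, which contradicts Lemma 3.2. ∎

*Proof of Theorem 2(b).* Put $r=n-j$. By (3) it suffices to show $Z(T,\mu)\in\lambda S^{r-1}$. This is clear if $T$ is singular, and it is Proposition 6.2 if $n$ is even.

Let $n$ be odd and $T$ positive definite. Group the tuples in $Z(T,\mu)$ by the $\Gamma$-orbit of their last vector $x$, and put $L_x=L\cap x^\perp$. The components of the other vectors along $x$ are determined by $T$. Their components in $x^\perp$ run over a coset of $L_x^{r-1}$ in $(L_x^\vee)^{r-1}$, or over the empty set, with prescribed Gram matrix. So $Z(T,\mu)$ is a sum of push-forwards of Heegner cycles for the lattices $L_x$.

The lattice $L_x$ is primitive of corank one in $L$. So $L_x^\vee/L_x$ is generated by $(n-10)+1=(n-1)-8$ elements. Since $L^\vee\to L_x^\vee$ is onto, the stabilizer of $x$ in $\Gamma$ acts trivially on $L_x^\vee/L_x$. Apply Proposition 6.2 on each $X_x$ and push forward. ∎

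## 7. Applications to K3 surfaces

*Proof of Theorem 1.* By Nikulin's theorem, $\Lambda$ has a unique primitive embedding in the K3 lattice up to isometry. Put $L=\Lambda^\perp(-1)$. It has signature $(n,2)$ with $n=20-\rho\ge14$.

The group $L^\vee/L\cong\Lambda^\vee/\Lambda$ is generated by $20-n$ elements. We have $20-n\le n-8$ for $n\ge14$, and $20-n\le n-10$ for $n\ge15$. So Theorem 2(b) applies to a finite cover $X$ of the arithmetic quotient of $\mathcal F_\Lambda$.

Let $\mathsf H^*\subset\mathrm{CH}^*(X)$ be the span of the Heegner cycles. It is a subring, by the product formula [YZZ]:
$$Z(T_1,\mu_1)\,Z(T_2,\mu_2)=\sum_{T=\left(\begin{smallmatrix}T_1&*\\ *&T_2\end{smallmatrix}\right)}Z(T,(\mu_1,\mu_2)).$$

We recall why $\mathsf H^*$ contains the pull-backs of the Noether–Lefschetz cycles; compare [Ku]. Let $\Lambda'\supset\Lambda$, and extend a basis of $\Lambda$ by vectors $v_1,\dots,v_r$ to a basis of $\Lambda'$. Consider the embeddings of $\Lambda'$ in the K3 lattice that extend the embedding of $\Lambda$. Projecting the $v_i$ to $L^\vee$ identifies these embeddings with the tuples $x\in\mu+L^r$ satisfying $Q(x)=T$. Here $T$ and $\mu$ are determined by $\Lambda'$ and the $v_i$.

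Let $N(\Lambda')$ be the sum of $Z(x)$ over the $\Gamma$-orbits of primitive embeddings. Up to a positive factor, this is the pull-back of the Noether–Lefschetz cycle of $\Lambda'$. Sorting all embeddings by their saturation gives
$$Z(T,\mu)=\sum_{\Lambda''}N(\Lambda''),$$
where $\Lambda''$ runs over the finitely many even overlattices of finite index of $\Lambda'$. By induction on the discriminant, $N(\Lambda')\in\mathsf H^r$.

So $\mathsf R^*(\mathcal F_\Lambda)$ injects into $\mathsf H^*$. Theorem 2 gives $\mathsf R^{n-2}=\mathbb Q\lambda^{n-2}$ and $\mathsf R^{n-1}=\mathsf R^n=0$. Finally $\lambda^{n-2}\ne0$, even in cohomology: as in [GK], it has positive degree on the complete subvariety used in Corollary 4.3. ∎

*Proof of Corollary 3.* We follow Petersen's reduction [Pe]. A class in $W_{34}H^{34}(\mathcal F_{2\ell})$ comes from the intersection cohomology of the Baily–Borel compactification. By hard Lefschetz it equals $\lambda^{15}\gamma$ for some $\gamma\in H^4(\mathcal F_{2\ell})$. By [BLMM], $H^4(\mathcal F_{2\ell})$ is spanned by special cycles. Theorem 2(a) then gives $\lambda^{15}\gamma\in\mathbb Q\lambda^{17}$. ∎

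*Proof of Proposition 4.* The lattice
$$U\oplus\langle14\rangle\oplus\langle-2\rangle^3$$
embeds primitively in $U\oplus U\oplus E_8(-1)$. To see this, use a primitive vector of square 14 in the second copy of $U$, and three pairwise orthogonal simple roots of $E_8$. Let $\Lambda$ be its orthogonal complement in the K3 lattice. Then $\Lambda$ has signature $(1,15)$, so $n=4$.

The number 7 is not a sum of three rational squares. Hence $\Lambda^\perp$ contains no rational isotropic plane, and the Baily–Borel boundary is a finite set. A general hyperplane section is therefore a complete threefold in the arithmetic quotient. The class $\lambda^3$ has positive degree on it, so $\lambda^3\ne0$. ∎

This class is nonzero in cohomology too. So the example is also an exception to the four-dimensional case of [Pe, Theorems 2.1 and 2.2], where the induction treats every three-dimensional moduli space as a Siegel threefold. We have not used those two theorems.
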